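# The maximum likelihood threshold of almost every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the maximum likelihood threshold of almost every Gaussian graphical model exactly. For almost all graphs with $n$ vertices, it equals the generic completion rank, and both are the least $r$ with $n+|E|\le nr-\binom r2$. More generally, if $(\log n)^C/n\le p\le 1-\varepsilon$, then this dimension count governs independence, rigidity and global rigidity of $G(n,p)$, up to a window of $o(n)$ edges. As a consequence we prove the conjecture of Krivelevich, Lew and Michaeli on the rigidity of $G(n,p)$ in high dimensions.

## 1. Introduction

Let $G$ be a graph with $n$ vertices and $e$ edges, and let $L_G$ be the space of symmetric matrices that vanish at the non-edges of $G$. The Gaussian graphical model of $G$ consists of the centred normal distributions whose inverse covariance lies in $L_G$. Its *maximum likelihood threshold* $\operatorname{mlt}(G)$ is the least number of samples for which the maximum likelihood estimate exists almost surely.

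The space $L_G$ has dimension $n+e$, and the symmetric matrices of rank $r$ have dimension $nr-\binom r2$. These agree when $r$ is the real number
$$\rho(G)=n+\tfrac12-\sqrt{(n-\tfrac12)^2-2e}.$$
Bernstein, Gortler and Theran [3] proved that a *generic* linear concentration model of dimension $n+e$ has threshold $\lceil\rho(G)\rceil$. Graphical models are coordinate subspaces and are far from generic. We show that almost all of them nevertheless obey the same formula.

### Previous results

Buhl [6] bounded $\operatorname{mlt}(G)$ in terms of clique number and treewidth. Uhler [16] bounded it above by the *generic completion rank* $\operatorname{gcr}(G)$. Gross and Sullivant [9] identified $\operatorname{gcr}(G)$ as the least $r$ for which $G$ is independent in the rigidity matroid of $\mathbb R^{r-1}$. Blekherman and Sinn [4] showed that the gap can be large: $K_{m,m}$ has generic completion rank $m$ and threshold $\Theta(\sqrt m)$.

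Bernstein, Dewar, Gortler, Nixon, Sitharam and Theran [2] obtained lower bounds from global rigidity. They conjectured that $\operatorname{mlt}=\operatorname{gcr}$ with high probability (whp) for Erdős–Rényi graphs. Their formal conjecture concerns constant average degree, and they proved it for small constants. Peled [13] has since determined $\operatorname{gcr}$ for all non-critical constants.

For growing degree, the best lower bounds come from rigidity. Krivelevich, Lew and Michaeli [11, Conjecture 1.11] conjectured that for $p=\omega(\log n/n)$, the graph $G(n,p)$ is whp rigid in dimension $(1-o(1))(1-\sqrt{1-p})n$. Peled and Peleg [14] proved this for $p=o(n^{-1/2})$. For larger $p$ it was known up to a constant factor, by Jordán, Liu and Villányi [10] for constant $p$ and by Krivelevich, Lew and Michaeli [12] in general. A related first-order result for rectangular matrices, in the language of tensor codes, appears in [17]. To our knowledge, even the leading constant of $\operatorname{mlt}(G(n,1/2))$ had not been determined.

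### New results

**Theorem 1.** For every $\varepsilon>0$ there are $c,C>0$ with the following property. Let $(\log n)^C/n\le p\le1-\varepsilon$, let $G\sim G(n,p)$, and put $\eta=(np)^{-c}$. Then whp, for all integers $2\le r\le n$:

* (a) if $r\ge\rho(G)+\eta$, then $G$ is independent in $\mathbb R^{r-1}$;
* (b) if $r\le\rho(G)-\eta$, then $G$ is rigid and globally rigid in $\mathbb R^{r-1}$.

Consequently, whp,
$$\lceil\rho(G)-\eta\rceil\le\operatorname{mlt}(G)\le\operatorname{gcr}(G)\le\lceil\rho(G)+\eta\rceil .$$

Let $\bar\rho$ be the value of $\rho$ at $e=p\binom n2$.

**Corollary 2.** In the setting of Theorem 1, suppose that $p\ge n^{-c}$, or that $\bar\rho$ stays bounded away from the integers. Then whp
$$\operatorname{mlt}(G)=\operatorname{gcr}(G)=\min\Big\{r:\ n+e\le nr-\tbinom r2\Big\}.$$
Taking $p=1/2$, this formula holds for all but an $o(1)$ fraction of the graphs on $n$ labelled vertices.

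**Corollary 3.** The conjecture of Krivelevich, Lew and Michaeli holds for every $p=\omega(\log n/n)$.

Our method does not reach constant average degree, so it does not settle that case of the conjecture in [2].

### Method

We repeatedly remove a block of vertices and lower the rank. Section 3 shows that this loses nothing in the dimension count, provided the edges leaving the block satisfy a stability condition. The degeneration used there is in the spirit of the differential Horace method of Alexander and Hirschowitz [1]. Section 4 proves stability for random graphs, through an inequality of the subspace-design type used in coding theory (see [5]). Section 5 chooses the blocks so that rounding errors do not accumulate.

## 2. Stress matrices

We work over $\mathbb C$. For $0\le r\le n$ and $P\in\mathbb C^{n\times r}$, put
$$W(G,P)=\{\Omega\in L_G:\Omega P=0\},\qquad \operatorname{ex}(G,r)=n+e-nr+\tbinom r2=\tbinom{n-r+1}2-\bar e,$$
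where $\bar e$ is the number of non-edges. If $P$ has rank $r$, the symmetric matrices with $\Omega P=0$ form a space of dimension $\binom{n-r+1}2$. Each non-edge imposes one condition, so $\dim W(G,P)\ge\operatorname{ex}(G,r)$.

Call $G$ **free at $r$** if $W(G,P)=0$ for generic $P$. Call $G$ **full at $r$** if, for generic $P$, we have $\dim W(G,P)=\operatorname{ex}(G,r)$ and the common kernel of $W(G,P)$ is the column space $\operatorname{col}P$. Both conditions are Zariski open among matrices $P$ of rank $r$, so one such $P$ suffices to verify them.

Freeness at $r$ clearly implies freeness at $r+1$. Fullness at $r$ implies fullness at $r-1$. Indeed, when a column of $P$ is deleted, the $\bar e$ conditions remain independent, so $W$ has the expected dimension and strictly grows. Its common kernel is then a proper subspace of $\operatorname{col}P$ containing the remaining columns.

After rescaling its rows, a generic $P$ has an all-ones column. Then $W(G,P)$ is the space of equilibrium stress matrices of a generic framework in dimension $r-1$. We use three known facts.

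* **(F1)** $G$ is free at $r$ if and only if it is independent in $\mathbb R^{r-1}$. The least such $r$ is $\operatorname{gcr}(G)$, and $\operatorname{mlt}(G)\le\operatorname{gcr}(G)$ [9, 16].
* **(F2)** If $G$ is full at $r$ and $2\le r<n$, then $G$ is rigid and globally rigid in $\mathbb R^{r-1}$. Rigidity is equivalent to $\dim W=\operatorname{ex}(G,r)$. Global rigidity is equivalent to the common kernel having dimension $r$ [8, Theorem 4.4].
* **(F3)** If $G$ is globally rigid in $\mathbb R^{r-1}$ and $r<n$, then $\operatorname{mlt}(G)\ge r+1$ ([2], using [7]).

So it suffices to prove that $G(n,p)$ is free just above $\rho$ and full just below it.

## 3. Removing a block of vertices

Let $A,B$ be disjoint vertex sets. Put $t=|A|$, let $1\le s\le t-2$, and put
$$u=t-s,\qquad \lambda=\frac{e(A,B)-s|B|}{u}.$$
For $X\in\mathbb C^{A\times s}$, let $\mathcal D(X)$ be the space of matrices $S\in\mathbb C^{A\times B}$ that are supported on edges and satisfy $X^TS=0$.

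**Definition.** The triple $(A,B,s)$ is **stable** if, for some number $\Delta$:

* **(S1)** every vertex of $A\cup B$ has at least $s$ and at most $\Delta-1$ neighbours in $A$;
* **(S2)** for generic $X$ and all $0\le j\le u$,
$$\dim\{S\in\mathcal D(X):\operatorname{rank}S\le j\}\le\lambda j-3\Delta\min(j,u-j).$$

By (S1), $\dim\mathcal D(X)=\lambda u$ for generic $X$. The case $j=1$ of (S2) gives $\lambda\ge3\Delta$.

**Proposition 4.** Let $V(G)=A\sqcup B$ with $(A,B,s)$ stable. Let $0\le r'\le|B|$, and put $r=r'+s$ and $h=\operatorname{ex}(G,r)-\operatorname{ex}(G[B],r')$.

* (a) If $G[B]$ is free at $r'$ and $h\le0$, then $G$ is free at $r$.
* (b) If $G[B]$ is full at $r'$ and $h>0$, then $G$ is full at $r$.

*Proof.* Choose generic matrices $X,\Gamma,\Theta,Y$ of sizes $A\times s$, $A\times r'$, $B\times s$ and $B\times r'$. Put $L_A=L_{G[A]}$ and $U=\ker X^T$, and define the linear space
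$$\mathcal H=\{(R,S)\in L_A\times\mathcal D(X):\ RX=0,\quad R\Gamma+SY=0,\quad S\Theta\in L_AX\}.$$

*Step 1: a formula for $h$.* Let $w=\dim\{R\in L_A:RX=0\}$. Write $U^s$ for the $A\times s$ matrices with columns in $U$, and let $f$ be the codimension of $L_AX\cap U^s$ in $U^s$.

The map $R\mapsto X^TRX$ sends $L_A$ onto the symmetric $s\times s$ matrices. To see this, let $Q$ be symmetric and orthogonal to its image, and let $x_a^T$ be the rows of $X$. Then $x_a^TQx_{a'}=0$ for every edge $aa'$ of $G[A]$. By (S1), $Qx_a=0$ for all $a$, so $Q=0$.

It follows that $f=us-\dim L_A+w+\binom{s+1}2$. Expanding the definition of $h$ gives
$$h=\dim L_A+e(A,B)-s|B|-ur'-us-\tbinom{s+1}2=\lambda u+w-f-ur'.\tag{1}$$

A symmetric matrix of rank $l$ has a nonsingular principal $l\times l$ submatrix, and it is a rational function of the corresponding $l$ rows. Hence the matrices in $L_A$ of rank at most $l$ form a set of dimension at most $l\Delta$. In particular $w\le u\Delta$. Also $f\le us$ and $s\le\Delta$.

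*Step 2: $\dim\mathcal H\le\max(h,0)$, and if $\dim\mathcal H=h>0$ then some $(R,S)\in\mathcal H$ has $\operatorname{rank}S=u$.*

Fix $X$. Partition the nonzero pairs $(R,S)\in L_A\times\mathcal D(X)$ with $RX=0$ according to $j=\operatorname{rank}S$ and $l=\operatorname{rank}[R\ S]$. Here $j\le l\le u$. Put $i=u-j$.

For a fixed pair, $R\Gamma+SY=0$ imposes $lr'$ independent linear conditions on $(\Gamma,Y)$. The image of $\Theta\mapsto S\Theta$ has codimension $is$ in $U^s$, so $S\Theta\in L_AX$ imposes at least $(f-is)_+$ conditions on $\Theta$. By the fibre dimension theorem, for generic $(\Gamma,Y,\Theta)$ the $(j,l)$ part of $\mathcal H$ has dimension at most
$$n_{j,l}=\lambda j-3\Delta\min(i,j)+\min(w,l\Delta)-lr'-(f-is)_+ .$$
This part excludes $0$ and is invariant under scaling, so it is empty if $n_{j,l}\le0$.

By (1), $n_{u,u}=h$. Now let $j<u$. If $r'<\Delta$, then
$$n_{j,l}\le\lambda j+w-jr'-f+is=h-i(\lambda-r'-s)<h.$$
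If $r'\ge\Delta$, then $n_{j,l}\le n_{j,j}$. The bounds $w\le u\Delta$ and $f\le us$ give
$$\min(w,j\Delta)-\tfrac juw\le\Delta\min(i,j),\qquad \tfrac juf-(f-is)_+\le s\min(i,j).$$
Hence $n_{j,l}\le\frac juh$. In both cases the parts with $j<u$ are empty if $h\le0$, and have dimension less than $h$ if $h>0$. This proves Step 2.

*Step 3: degeneration.* For small $z\ne0$, the matrix
$$P_z=\begin{pmatrix}X&z\Gamma\\ z\Theta&Y\end{pmatrix}$$
has rank $r$. Write elements of $L_G$ as
$$\Omega=\begin{pmatrix}R/z&S\\ S^T&\Omega'\end{pmatrix}.$$
Then $\Omega P_z=0$ reads
$$RX+z^2S\Theta=0,\quad R\Gamma+SY=0,\quad S^TX+z\Omega'\Theta=0,\quad zS^T\Gamma+\Omega'Y=0 .$$
Let $W_z$ be the space of solutions $(R,S,\Omega')$. Along some sequence $z\to0$, these spaces have constant dimension and converge to a space $W_0$. The first equation gives $S\Theta\in L_AX$ for every $z\neq0$, and this passes to the limit. Therefore
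$$W_0\subseteq\mathcal H\oplus W(G[B],Y).\tag{2}$$

In case (a) the right side of (2) is zero, so $G$ is free at $r$.

In case (b) the right side has dimension at most $h+\operatorname{ex}(G[B],r')=\operatorname{ex}(G,r)$, and the left side has at least this dimension. So (2) is an equality, $\dim W_z=\operatorname{ex}(G,r)$, and $\dim\mathcal H=h$.

It remains to bound the common kernel. Multiplying the rows in $A$ by $z$ does not change $\ker\Omega$. The resulting matrices converge to
$$\begin{pmatrix}R&0\\ S^T&\Omega'\end{pmatrix},\qquad (R,S,\Omega')\in W_0.$$
Suppose all of these kill $(v_A,v_B)$. Taking $R=0$ and $S=0$ gives $v_B\in\operatorname{col}Y$. Taking $\Omega'=0$ and $\operatorname{rank}S=u$ gives $v_A\in\operatorname{col}X$. So their common kernel has dimension at most $r$. By semicontinuity of rank, the same holds for $W(G,P_z)$ for small $z$ in our sequence. Thus $G$ is full at $r$. ∎

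## 4. Stability in random graphs

Fix $\varepsilon\le1/2$ and let $1/n\le p\le1-\varepsilon$. Implied constants depend only on $\varepsilon$. We work at a *scale* $d$ with $(\log n)^{1000}\le d\le n$, and all estimates are uniform in $d$.

For a subspace $T\subseteq\mathbb C^A$ and a set $N\subseteq A$, let $T[N]$ be the subspace of vectors in $T$ supported on $N$. Write $\|y\|$ for the distance from a real number $y$ to the nearest integer.

### 4.1 Small blocks

Put $\alpha=\varepsilon/5$. Suppose $p/5\le s/t\le(1-\alpha)p$, and put $u=t-s$ and $\beta=(pt-s)/u$. Since $p-\beta=(1-p)s/u$, we have
$$u\ge\varepsilon t,\qquad \alpha p\le\beta\le(1-\alpha)p.\tag{3}$$

**Lemma 5.** Let $s,t$ be as above, with $|A|=t$ and $\delta:=pt=\Theta(d^{0.27})$. Let $X\in\mathbb C^{A\times s}$ have all maximal minors nonzero, and put $U=\ker X^T$. Let $N_1,\dots,N_g$ be independent uniformly random subsets of $A$ of prescribed sizes $(1+o(1))\delta$, where $pg\ge d^{0.99}$. Then, with probability at least $1-\exp(-d^{0.7})$, every subspace $T\subseteq U$ satisfies
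$$\sum_b\dim T[N_b]\le\frac ju\sum_b(|N_b|-s)-\frac\alpha3\,pg\min(j,u-j),\qquad j=\dim T.$$

*Proof. Step 1: a fixed subspace.* Let $J\subseteq A$ have size $s+j$, and let $N$ be a uniformly random set of a given size. We claim that
$$\dim T[N]\ \text{ is stochastically dominated by }\ (|N\cap J|-s)_+.\tag{4}$$

Every nonzero vector in $U$ has more than $s$ nonzero entries. Hence a subspace of $U$ of dimension $y\ge1$ has support of size at least $y+s$. Generate $N$ by deleting random elements of $A$ one at a time. When $k$ elements remain and $\dim T[N]=y\ge1$, the dimension drops by one with probability at least $(y+s)/k$. The process $(|N\cap J|-s)_+$ drops from $y$ with probability exactly $(y+s)/k$. Both processes move by steps of at most one, so they can be coupled to give (4).

*Step 2: counting subspaces.* The *profile* of $T$ is the list consisting of $\dim T$ and the numbers $\dim T[N]$ for $|N|\le2\delta$. Call $T$ *$\sigma$-simple* if it is spanned by at most $\sigma$ vectors with supports of size at most $2\delta$, possibly together with one space $U[A\setminus Z]$ with $|Z|\le\sigma$. We claim that the number of profiles of $\sigma$-simple subspaces is at most
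$$\exp(O(\sigma\delta^2\log n))\le\exp(O(\sigma d^{0.55})).\tag{5}$$

There are $n^{O(\sigma\delta)}$ choices of $Z$ and of the supports. Once these are fixed, the real and imaginary parts of the vectors give $v\le4\sigma\delta$ real variables. The profile is determined by the ranks of $n^{O(\delta)}$ matrices, namely those spanning the spaces $T+\mathbb C^N$. Each condition "rank less than $k$" is the vanishing of one real polynomial of degree at most $2n$, the sum of the squared moduli of the $k\times k$ minors. By the theorem of Rónyai, Babai and Ganapathy [15], $m$ polynomials of degree at most $2n$ in $v$ variables have at most $\binom{2nm+v}{v}\le(2nm+1)^v$ zero patterns. This proves (5).

*Step 3: dimension $1\le j\le u/2$.* The hypergeometric variable $H=|N_b\cap J|$ has variance $O(\delta)$, and
$$\mathbb EH-s=pj-(p-\beta)u+o(\delta).$$
If $j\le\alpha u/2$, the right side is $-\Omega(\delta)$. Chernoff's bound then gives $\mathbb E(H-s)_+\le2\delta e^{-\Omega(\delta)}=o(p)$. Otherwise $pj=\Omega(\delta)$, and $u\ge2j$ gives $\mathbb E(H-s)_+\le(2\beta-p)_+j+o(pj)$. In both cases, (3) and (4) yield
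$$\mathbb E\dim T[N_b]\le(\beta-\alpha p+o(p))j.$$

The variables $\dim T[N_b]$ are independent and lie in $[0,2\delta]$. So the inequality
$$\sum_b\dim T[N_b]\le(\beta-\alpha p/2)gj\tag{6}$$
fails with probability at most $\exp(-\Omega(pgj/\delta))\le\exp(-jd^{0.71})$. By (5), we may take a union bound over all $j\le u/2$ and all profiles of $j$-simple subspaces of dimension $j$.

For an arbitrary $T$, the subspace $T'=\sum_bT[N_b]$ is $(\dim T')$-simple and has the same left side in (6). Hence (6) holds for all $T$ of dimension at most $u/2$.

*Step 4: codimension $1\le i\le u/2$.* Let $T$ have codimension at least $i$ in $U$. Put
$$f_T(N)=\dim U[N]-\dim T[N],\qquad M=pi+\log n,\qquad E_T=\sum_b\mathbb E\min(M,f_T(N_b)).$$
We prove two lower bounds on $E_T$.

Apply (4) to a superspace of $T$ of codimension exactly $i$. It shows that $f_T(N_b)$ stochastically dominates $\min(|N_b|-s,H)$, where now $H=|N_b\setminus J|$ has mean $\mu=(1+o(1))pi$ and variance at most $\mu$. Put $M'=\min(M,|N_b|-s)$, which tends to infinity. Then
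$$\mathbb E\min(M',H)\ge\min(M',\mu)-o(\mu).$$
Indeed, the loss is at most $\mu/(M'-\mu)$ if $\mu\le M'/2$, and at most $\sqrt\mu$ otherwise. Since $|N_b|-s\ge(2-o(1))\beta i$ and $\min(p,2\beta)\ge\beta+\alpha p$, we get
$$E_T\ge(\beta+\alpha p-o(p))gi.\tag{7}$$

Next let $\sigma=\sigma(T)\ge1$ be the least size of a set $Z$ with $U[A\setminus Z]\subseteq T$. For an $s$-set $I\subseteq A$ and $a\notin I$, the space $U[I\cup\{a\}]$ is a line. Let $Z_I$ be the set of $a$ for which this line is not in $T$. The other lines span $U[A\setminus Z_I]$, so $|Z_I|\ge\sigma$. Reveal $s$ elements of $N_b$, call them $I$, and then reveal one more. It lies in $Z_I$ with probability at least $\sigma/t$, and then $f_T(N_b)\ge1$. Thus
$$E_T\ge g\sigma/t.\tag{8}$$

Using (7) when $pi\ge\log n$, and (8) otherwise, gives $E_T/M=\Omega(g\sigma/(t\log n))$. By (7) and Chernoff's bound for the truncated variables, the inequality
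$$\sum_bf_T(N_b)\ge(\beta+\alpha p/2)gi\tag{9}$$
fails with probability at most $\exp(-\Omega(E_T/M))\le\exp(-\sigma d^{0.71})$. By (5), we may take a union bound over all $i$, all $\sigma$, and all profiles of $\sigma$-simple subspaces that have codimension at least $i$ and $\sigma(T)=\sigma$.

For an arbitrary $T$ of codimension $i$, choose a smallest $Z$ and put
$$T'=U[A\setminus Z]+\sum_bT[N_b]\subseteq T.$$
Then $\sigma(T')=\sigma(T)$, and $f_{T'}(N_b)=f_T(N_b)$ for all $b$. Moreover $T'$ is $\sigma(T)$-simple, because $U[A\setminus Z]$ has codimension at most $|Z|$ in $U$. So (9) holds for $T$.

Finally, $\frac1u\sum_b(|N_b|-s)=(1+o(1))\beta g$, so (6) and (9) give the lemma. ∎

### 4.2 Larger blocks

Let $G\sim G(n,p)$ have vertex set $[n]$. By Chernoff's bound, whp every vertex $v$ and every interval $I\subseteq[n]$ satisfy
$$\deg(v,I)=p|I|+O\big(\sqrt{p|I|\log n}+\log n\big).\tag{10}$$
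A *near-interval* at scale $d$ is the union of an interval and at most $d^{0.51}$ further vertices.

Section 5 needs blocks too large for the union bound of Lemma 5. We obtain them by specializing $X$ to a block diagonal matrix, with a number of blocks that depends on the rank being tested.

**Proposition 6.** Fix a scale $d$. Outside an event of probability at most $\exp(-d^{0.6})$, condition (10) implies the following. The triple $(A,B,s)$ is stable whenever $A,B$ are disjoint near-intervals with
$$\tfrac12d^{0.52}\le p|A|\le4d^{0.52},\qquad \tfrac12d\le p|B|\le2d,\qquad \tfrac p4\le\tfrac s{|A|}\le(1-\tfrac\varepsilon4)p.$$

*Proof.* Use $t,u,\lambda,\beta$ as above. By (10), condition (S1) holds with $\Delta=2pt=O(d^{0.52})$.

*Partitions.* Split $B$ into $\lceil\log^2n\rceil$ *groups* $F$. Take these to be near-intervals of equal size up to $O(1)$, so that $p|F|\ge d^{0.99}$.

Put $a_0=\lceil d^{1/4}\rceil$. For each integer $a\in[a_0,3a_0]$, split $A$ into blocks $A_1,\dots,A_a$ of sizes $t_k=t/a+O(1)$, each the union of an interval and $O(d^{0.26})$ further vertices. Write $s=\sum s_k$ with $s_k=s/a+O(1)$, and put $u_k=t_k-s_k$. Then $pt_k=\Theta(d^{0.27})$. By (10), every vertex has $(1+o(1))pt_k$ neighbours in $A_k$.

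Let $X_k$ be a fixed $A_k\times s_k$ Vandermonde matrix with distinct nodes, and put $U_k=\ker X_k^T$. For $b\in B$, let $N_b$ be its neighbourhood in $A$. Conditional on their sizes, the sets $N_b\cap A_k$ for $b\in F$ are independent and uniform. Over all $A,B,s,a$ there are only $\exp(O(d^{0.51}\log n))$ triples $(A_k,F,s_k)$. So we may assume that the conclusion of Lemma 5 holds for all of them. The rest of the proof is deterministic.

*A subspace inequality.* Fix $a$. Let $X=\operatorname{diag}(X_1,\dots,X_a)$ and $U=\bigoplus U_k$. Put
$$\lambda_{F,k}=\frac{e(A_k,F)-s_k|F|}{u_k},\qquad \lambda_F=\frac1u\sum_ku_k\lambda_{F,k},\qquad \varphi_F(T)=\sum_{b\in F}\dim T[N_b].$$
Then $\sum_F\lambda_F=\lambda$ and $\varphi_F(U)=\lambda_Fu$. By (10), $e(A_k,F)=t_k(p|F|+O(d^{0.51}))$. Hence $\lambda_{F,k}$ and $\lambda_F$ both equal $\beta|F|(1+O(d^{-0.27}))$.

Let $T\subseteq U$ have dimension $j$. Let $T_k$ be the projection to $U_k$ of $T\cap(U_k\oplus\dots\oplus U_a)$, and put $j_k=\dim T_k$. Then $\sum j_k=j$. Applying the same filtration to $T[N_b]$ gives
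$$\dim T[N_b]\le\sum_k\dim T_k[N_b\cap A_k].$$
Sum Lemma 5 over $k$, and use $\sum_ku_k(\lambda_{F,k}-\lambda_F)=0$. This gives
$$\varphi_F(T)\le\lambda_Fj-p|F|\Big(\frac\alpha3\,m(T)-O(d^{-0.27})\min(j,u-j)\Big),\tag{11}$$
where $m(T)=\sum_k\min(j_k,u_k-j_k)$. Since $u_k=u/a+O(1)$, we have
$$m(T)=\min(j,u-j)\quad\text{if }\min(j,u-j)\le\frac u{3a}.\tag{12}$$
Also $j$ is within $m(T)$ of a sum of some of the $u_k$, so in all cases
$$m(T)\ge\frac ua\Big\|\frac{aj}u\Big\|-O(a).\tag{13}$$

*Counting matrices.* The family $\{(X,S):S\in\mathcal D(X),\ \operatorname{rank}S\le j\}$ is closed, and its fibres over $X$ are cones. Their dimension is therefore upper semicontinuous in $X$. So for each $0<j<u$ it suffices to prove the bound in (S2) for one of our block diagonal matrices. The cases $j=0$ and $j=u$ are immediate.

Order the columns of $S\in\mathcal D(X)$ group by group. Let $T_{<b}$ be the span of the columns before $b$. Call $b$ a *pivot* if column $b$ is not in $T_{<b}$. Put $n_b(S)=\dim U[N_b]\le\Delta$ if $b$ is a pivot, and $n_b(S)=\dim T_{<b}[N_b]$ otherwise.

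Partition the matrices into finitely many constructible sets according to their pivots and the numbers $n_b$. Within one such set, once the earlier columns are fixed, column $b$ lies in a space of dimension $n_b$. Thus
$$\dim\{S\in\mathcal D(X):\operatorname{rank}S\le j\}\le\max_{\operatorname{rank}S\le j}\ \sum_bn_b(S).$$
If $T\subseteq U$ is any $j$-dimensional space containing $\operatorname{col}S$, then
$$\sum_bn_b(S)\le\sum_F\varphi_F(T)+\Delta j.\tag{14}$$

*Case 1: $j<u/(8a_0)$.* Take $a=a_0$. By (11) and (12), the right side of (14) is at most $\lambda j-\Omega(dj)$.

*Case 2: $\min(j,u-j)\ge u/(8a_0)$.* The points $aj/u$, for $a_0\le a\le3a_0$, advance around $\mathbb R/\mathbb Z$ in equal steps of length between $1/(8a_0)$ and $1/2$. They cannot all lie in an open arc of length $1/4$. So we can choose $a$ with $\|aj/u\|\ge1/8$.

Since $a^2=o(u)$, (13) gives $m(T)=\Omega(ud^{-1/4})$. By (11), the right side of (14) is at most $\lambda j-\Omega(d^{3/4}u)$.

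*Case 3: $1\le i:=u-j<u/(8a_0)$.* Take $a=a_0$. Every $T\subseteq U$ of codimension $i'\ge i$ satisfies
$$\varphi_F(T)+\Delta i'\le\lambda_Fu-(1+\alpha/4)\lambda_Fi.\tag{15}$$
To check this, note that $\Delta=o(\lambda_F)$ and $\lambda_F\le p|F|$. If $i'\le u/(3a_0)$, then (15) follows from (11) and (12). Otherwise $i'>2i$, and (15) follows from (11) with $m(T)\ge0$.

Let $T_F$ be the span of the columns up to the end of group $F$, and let $i_F\ge i$ be its codimension. If $F$ contains more than $i_F$ pivots, then the codimension at least halves during $F$. This happens for at most $\log_2n$ groups, an $o(1)$ fraction of them. For these groups use $\sum_{b\in F}n_b\le\lambda_Fu$. For the others use $\sum_{b\in F}n_b\le\varphi_F(T_F)+\Delta i_F$ and (15). Altogether,
$$\sum_bn_b(S)\le\lambda u-(1+\alpha/4-o(1))\lambda i=\lambda j-\Omega(di).$$

In each case the saving below $\lambda j$ exceeds $3\Delta\min(j,u-j)$. This proves (S2). ∎

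## 5. Proof of Theorem 1

Write $\rho(B)=\rho(G[B])$ and $\kappa(B)=|B|-\rho(B)$. Then $G[B]$ has $\kappa(B)(\kappa(B)+1)/2$ non-edges, so
$$\operatorname{ex}(G[B],r)=\tfrac12\,y\,(2\kappa(B)+y+1),\qquad y=\rho(B)-r.\tag{16}$$

Put $x=1-\sqrt{1-p}$, so that $p/2\le x\le(1-\varepsilon/2)p$. At scale $d$ put $q=\lceil d^{0.505}\rceil$. Suppose $p|B|=\Theta(d)$ and $B$ is the union of an interval and at most $q$ further vertices. Then (10) gives $e(B)=p|B|^2/2+O(q|B|)$, and therefore
$$\rho(B)=x|B|+O(q).\tag{17}$$

Ranks are integers, so we need to control the fractional part of $\rho(B)$.

**Lemma 7.** Let $\nu$ be an integer with $d=p\nu\ge(\log n)^{1000}$ and $\nu+d^{0.51}/p\le n$. Outside an event of probability at most $n^{-2}$, condition (10) implies the following. For every real $y$ there is a set $B=[\ell]\cup J$ with
$$\|\rho(B)-y\|=O(d^{-0.495}),$$
where $\nu\le\ell\le\nu+d^{0.508}/p$, and $J$ consists of $q$ of the $\lceil d^{0.508}\rceil$ vertices following $\ell$.

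*Proof.* Call these following vertices the *pool* of $\ell$. Their degrees into $[\ell]$ are independent binomial variables of variance $\Theta(d)$. By the central limit theorem and Chernoff's bound, we may assume that every pool contains $q$ vertices of degree at least $p\ell+\sqrt d$ into $[\ell]$, and $q$ of degree at most $p\ell-\sqrt d$. By Hoeffding's inequality and a union bound, we may also assume that every $q$-set $J$ satisfies
$$\big|e(J)-p\tbinom q2\big|\le2q^{3/2}\sqrt{\log n}=o(q\sqrt d).$$

Regard $\rho$ as a function of the numbers of vertices and edges. In the range considered, its partial derivatives are $O(p)$ and $\Theta(1/\nu)$ respectively. Let $z_\ell$ be its value at $\ell+q$ vertices and $e([\ell])+qp\ell+p\binom q2$ edges. Then $|z_{\ell+1}-z_\ell|=O(p)$. As in (17), $z_\ell=x\ell+O(q)$, so the first and last of these values differ by more than $1$. Hence some $y'\in y+\mathbb Z$ is within $O(p)$ of some $z_\ell$.

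The high-degree and low-degree choices of $J$ put $\rho([\ell]\cup J)$ on opposite sides of $z_\ell$, at distance $\Omega(q\sqrt d/\nu)=\Omega(pd^{0.005})$. They therefore lie on opposite sides of $y'$. Pass from one choice to the other by exchanging one vertex at a time. By (10), each exchange changes the number of edges by $O(q)$, and so changes $\rho$ by $O(q/\nu)=O(d^{-0.495})$. One of the intermediate sets works. ∎

Put $\gamma=\varepsilon/1000$, $C=3000/\gamma$, $c=\gamma/3$ and $D=np$, and define
$$\theta(\nu)=D^{\gamma/2}(p\nu)^{-\gamma}.$$
We prove fullness and freeness together. Upper signs refer to fullness and lower signs to freeness. The plan is to remove blocks while keeping $\rho(B)-r$ close to $\pm\theta(|B|)$, until the statement becomes trivial.

**The sizes.** Put $\xi=x$ for fullness and $\xi=(1+\gamma)p-x$ for freeness. In both cases $\gamma p\le\xi\le p$. Let $\nu_*$ solve $\theta(\nu_*)=\xi\nu_*$. Then $p\nu_*=\Theta(D^{\gamma/(2+2\gamma)})$, so $p\nu_*\ge(\log n)^{1000}$. For $\nu\ge\nu_*$ we have $\theta(\nu)\le\xi\nu$.

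Choose integers $n=\nu_0>\nu_1>\dots>\nu_L=\lceil\nu_*\rceil$ so that the scales $d_i=p\nu_i$ satisfy
$$d_i^{0.52}\le d_i-d_{i+1}\le3d_i^{0.52}.$$
Put $\tau_i=1-\nu_{i+1}/\nu_i=\Theta(d_i^{-0.48})$. There are at most $n$ scales, and they do not depend on $G$. So whp (10) holds, together with the conclusions of Proposition 6 for all $i<L$ and of Lemma 7 for all $0<i<L$.

**The sets and ranks.** We choose sets $B_i$ and integers $r_i$, and write $\theta_i=\pm(\rho(B_i)-r_i)$.

* Let $B_0=[n]$. Take $r_0=\lfloor\rho(G)-2\theta(n)\rfloor$ for fullness and $r_0=\lceil\rho(G)+2\theta(n)\rceil$ for freeness. Then $2\theta(n)\le\theta_0\le2$.
* For $0<i<L$, use Lemma 7 with $\nu=\nu_i$ to choose $B_i$ and $r_i$ with $\theta_i=\theta(\nu_i)+O(d_i^{-0.495})$.
* Let $B_L=[\nu_L]$. Take $r_L=0$ for fullness and $r_L=\lceil(1+\gamma)d_L\rceil$ for freeness. By (17), $\theta_L=\theta(\nu_L)+O(d_L^{0.505})$, where $\theta(\nu_L)=\Theta(d_L)$.

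Since $\theta(\nu_i)\ge d_i^{-\gamma/2}$, we obtain
$$\theta_i=\theta(\nu_i)\big(1+O(d_i^{-0.49})\big)\quad(i\ge1),\qquad \kappa(B_i)=\sqrt{1-p}\,\nu_i\big(1+O(d_i^{-0.49})\big)\quad(i\ge0).\tag{18}$$
These relative errors are $o(\tau_i)$. Hence, for $1\le i<L$,
$$\theta_{i+1}=\big(1+(\gamma+o(1))\tau_i\big)\theta_i,\qquad |\theta_{i+1}-\theta_i|\le(\gamma+o(1))p\tau_i\nu_i.\tag{19}$$
For $i=0$ we have $0<\theta_1<\theta_0\le2$, so the second estimate in (19) still holds.

**Each step is stable.** The sets $B_i$ are nested. The set $A_i=B_i\setminus B_{i+1}$ has size $(1+o(1))\tau_i\nu_i$, and both $A_i$ and $B_{i+1}$ are near-intervals at scale $d_i$. Put $s_i=r_i-r_{i+1}$. By (17) and (19),
$$\big|s_i-x|A_i|\big|\le2\gamma p|A_i|.$$
So Proposition 6 shows that $(A_i,B_{i+1},s_i)$ is stable. As $0<s_i<|A_i|$ and $0\le r_L\le|B_L|$, we also have $0\le r_i\le|B_i|$ for all $i$.

**The excess is monotone.** By (16),
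$$\pm\operatorname{ex}(G[B_i],r_i)=\tfrac12\theta_iM_i,\qquad M_i=2\kappa(B_i)\pm\theta_i+1.$$
We have $0<M_i\le3\nu_i$. For freeness, positivity follows from $\xi=\sqrt{1-p}-(1-p)+\gamma p<\sqrt{1-p}$. By (18) and (19),
$$M_i-M_{i+1}\ge(2\sqrt\varepsilon-\gamma-o(1))\tau_i\nu_i\ge\tfrac\varepsilon3\tau_iM_i,\qquad \theta_{i+1}\le(1+2\gamma\tau_i)\theta_i.$$
Since $2\gamma<\varepsilon/3$, the product $\theta_iM_i$ strictly decreases with $i$. So
$$\operatorname{ex}(G[B_i],r_i)-\operatorname{ex}(G[B_{i+1}],r_{i+1})$$
is positive for fullness and negative for freeness, as Proposition 4 requires.

**Induction.** Every graph is full at $0$, which gives the base case for fullness. For freeness, (10) shows that all degrees in $G[B_L]$ are less than $r_L$. A row of a matrix in $W(G[B_L],P)$ is then a linear relation among at most $r_L$ generic vectors in $\mathbb C^{r_L}$, so it is zero.

Now apply Proposition 4 for $i=L-1,\dots,0$. It shows that $G$ is full at $\lfloor\rho(G)-2\theta(n)\rfloor$ and free at $\lceil\rho(G)+2\theta(n)\rceil$. Finally, $2\theta(n)=2D^{-\gamma/2}\le\eta$. Monotonicity in $r$ and (F1)–(F3) give Theorem 1. ∎

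## 6. Proofs of the corollaries

*Proof of Corollary 2.* It suffices to show that whp $\|\rho(G)\|>\eta$. Whp $e=(1+o(1))p\binom n2$, and in this range $\rho$ increases with $e$ at rate $\Theta(1/n)$. The values of $e$ with $\|\rho\|\le\eta$ therefore form intervals of length $O(\eta n)$, separated by gaps of length $\Theta(n)$.

The distribution of $e$ is unimodal, and its largest atom is $O(1/(n\sqrt p))$. So these intervals have total probability $O(\eta+\eta/\sqrt p)$. This tends to zero if $p\ge n^{-c}$. If $p<n^{-c}$, Chebyshev's inequality gives $\rho(G)=\bar\rho+o(1)$ whp, and the hypothesis on $\bar\rho$ applies. ∎

*Proof of Corollary 3.* By passing to subsequences, we may assume that $p$ lies in one of three ranges.

* If $np$ is at most a fixed power of $\log n$, the statement is the theorem of Peled and Peleg [14].
* If $p$ is in the range of Theorem 1 for some fixed $\varepsilon$, use part (b) and the fact that whp $\rho(G)=(1+o(1))(1-\sqrt{1-p})n$.
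* If $p\to1$, couple $G(n,p)$ to contain $G(n,1-\varepsilon)$. The latter is whp rigid in dimension $(1-\sqrt\varepsilon-o(1))n$, and $\varepsilon>0$ is arbitrary. ∎
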